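\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,citecolor=cyan]{hyperref}
\usepackage[a4paper,lmargin=3cm,rmargin=3cm,tmargin=4cm,bmargin=4cm]{geometry}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\duality}[1]{\left\langle{#1}\right\rangle}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
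\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{An isomorphic Banach--Stone theorem for Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the linear isomorphism class of the Lipschitz-free space $\F(M)$ can determine the metric space $M$. Let $M$ be a closed manifold with the Carnot--Carath\'eodory metric of a generic distribution whose rank and corank lie in a suitable range, and let $N$ be any closed sub-Riemannian manifold of step at most two. We prove that $\F(M)$ and $\F(N)$ are isomorphic if and only if $M$ and $N$ are bi-Lipschitz equivalent, and that in this case a diffeomorphism carries one distribution onto the other. For such $M$, the algebra of operators on $\F(M)$ admits a unital homomorphism into $L_\infty(M)$, so $\F(M)$ is not isomorphic to its square. We also prove that Carnot groups of step two are classified by their free spaces. The proofs represent operators between free spaces by families of measures and show that the atoms of these measures respect Lie brackets.
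\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and preliminaries}

Let $(M,d)$ be a complete metric space with a base point $0$. The real Lipschitz functions on $M$ form a vector space $\Lip(M)$, on which the least Lipschitz constant $\norm{\cdot}_L$ is a seminorm. Those that vanish at $0$ form a Banach space $\Lip_0(M)$. The evaluations $\delta(x)$, $x\in M$, generate a closed subspace $\F(M)$ of $\Lip_0(M)^*$. This is the \emph{Lipschitz-free space} over $M$, and its dual is $\Lip_0(M)$; see \cite{GK,Weaver}.

Bi-Lipschitz equivalent metric spaces have isomorphic free spaces. A basic question of the theory goes the other way: how much of $M$ can be read from the Banach space $\F(M)$? For linear \emph{isometries} there are answers of Banach--Stone type, in which pairs of points of $M$ are recognised as extreme points of the unit ball \cite{Weaver,APS3}.

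Extreme points say nothing about isomorphisms, and many results show that isomorphisms forget a great deal. All infinite compact metric spaces $K$ give the same space $\F(C(K))$ \cite{DF}. All subsets of $\RR^n$ with interior points give the same free space \cite{Kaufmann}, and hence, by a partition of unity, so do all closed Riemannian $n$-manifolds. The metric spaces whose free space is Pe{\l}czy\'nski's universal space form a complete analytic class \cite{Smith}. Free spaces have been told apart by properties such as embeddability into $L_1$ \cite{NS}, the Radon--Nikod\'ym property \cite{AGPP} and the Dunford--Pettis property \cite{Mason}. The closest result to ours is due to C\'uth and Kalenda \cite{CK}: an infinite-dimensional Banach space $Y$ with $\F(Y)\cong\F(\ell_2)$ is isomorphic to $\ell_2$. Its proof also goes through a Banach space property, complementability in the bidual. We know of no earlier result that builds a map between the underlying metric spaces out of an arbitrary isomorphism of their free spaces. We do this here for a large class of compact geodesic spaces.

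Our starting point is the work of Aliaga, Perneck\'a and Smith \cite{APS}. They study functionals on $\Lip_0(M)$ through De Leeuw representations, which are measures that integrate difference quotients. The part of a representation lying over a single point of the diagonal is a derivation at that point \cite[Section 6]{APS}. We apply this idea to all the functionals ``derivative of $P^*g$ at $x$'' attached to an operator $P$ between free spaces. It turns out that their point derivations behave like derivatives of maps, although no map is given.

Let us describe the metric spaces in question; a general reference is \cite{Montgomery}. Unless stated otherwise, a \emph{sub-Riemannian manifold} will mean a closed connected smooth manifold $M$ with a smooth subbundle $H\subset TM$ of rank $r=r_M\geq2$, equipped with an inner product and of step at most two, that is, $H+[H,H]=TM$. Vectors in $H$ are called \emph{horizontal}. The Carnot--Carath\'eodory distance $d(x,y)$ is the least length of a horizontal curve from $x$ to $y$. Up to bi-Lipschitz equivalence it depends only on the distribution $H$. We use the letter $H$ for the distribution on every manifold.

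The Lie bracket of horizontal vector fields induces a surjective linear map $\Lambda^2H_x\to T_xM/H_x$ at each point. Its kernel $R_x$ is the space of \emph{relations} at $x$, and these spaces form a smooth subbundle $R$ of $\Lambda^2H$. The \emph{tangent group} $G_x$ is the Carnot group with Lie algebra $H_x\oplus(\Lambda^2H_x/R_x)$. Homomorphisms of Carnot groups are understood to preserve the grading. Thus a linear isomorphism $\beta:H_x\to H_y$ exhibits $G_y$ as a quotient of $G_x$ exactly when $\Lambda^2\beta(R_x)\subset R_y$.

Let $\mathcal{P}(M)$ be the manifold of pairs $(x,[e])$, where $e:\RR^r\to H_x$ is a linear isomorphism taken up to non-zero scalar multiples. The formula
\[
\Theta_M(x,[e])=(\Lambda^2e)^{-1}(R_x)
\]
defines a smooth map from $\mathcal{P}(M)$ to a Grassmannian of subspaces of $\Lambda^2\RR^r$.

\begin{definition}
We call $M$ \emph{separated} if $G_x$ and $G_y$ are non-isomorphic whenever $x\neq y$. We call $M$ \emph{rigid} if $\Theta_M$ is an injective immersion.
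\end{definition}

Injectivity of $\Theta_M$ says that $M$ is separated and that only scalar maps of $H_x$ preserve $R_x$. The immersion property is the infinitesimal form of the same requirement. Here is our main result.

\begin{theorem}\label{th:main}
Let $M$ be a rigid sub-Riemannian manifold and let $N$ be any sub-Riemannian manifold. Then the following are equivalent:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\F(N)$ is isomorphic to $\F(M)$;
\item $N$ has the same rank and dimension as $M$, and $\F(N)$ is isomorphic to a complemented subspace of $\F(M)$;
\item $N$ and $M$ are bi-Lipschitz equivalent;
\item there is a diffeomorphism $\phi:N\to M$ with $D\phi(H_y)=H_{\phi(y)}$ for all $y\in N$.
\end{enumerate}
\end{theorem}

Some hypothesis on $M$ is needed, as the Riemannian case shows. In a suitable range of dimensions, however, ours holds for almost all distributions in the sense of Baire category.

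\begin{theorem}\label{th:generic}
Let $M$ be a closed connected manifold of dimension $n=r+k$, and give the set of rank $r$ distributions on $M$ the $C^\infty$ topology.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $k\geq24$ and $r\geq26k$, then the distributions that have step two and are rigid form a residual set.
\item If $k\binom r2>r^2+k^2+2n$, for instance if $r=7$ and $k=5$, then the separated distributions are residual in the open set of distributions of step two.
\end{enumerate}
\end{theorem}

We have not tried to optimise these bounds. They show, for example, that every closed connected parallelisable manifold of dimension at least $648$ has a geodesic metric whose free space remembers even the differentiable structure, in the sense of Theorem \ref{th:main}.

The free spaces over Banach spaces, Carnot groups and many other metric spaces are isomorphic to their own infinite $\ell_1$-sums \cite{Kaufmann,CCD,AACD}. This is what makes Pe{\l}czy\'nski's decomposition method so effective in the subject. As far as we know, no infinite-dimensional free space was known to differ even from its square. We denote by $\mathcal{B}(X)$ the algebra of bounded operators on $X$.

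\begin{theorem}\label{th:square}
If $M$ is separated, there is a bounded unital algebra homomorphism $\sigma:\mathcal{B}(\F(M))\to L_\infty(M)$ whose range contains $C^\infty(M)$. Consequently, $\F(M)^m$ is isomorphic to a complemented subspace of $\F(M)^l$ only if $m\leq l$. In particular, $\F(M)$ is not isomorphic to $\F(M)\oplus\F(M)$.
\end{theorem}

The same method shows that tangent groups are isomorphic invariants, with no genericity assumption. Almost everywhere statements refer to a smooth volume measure, and $|E|$ denotes the volume of $E$.

\begin{theorem}\label{th:tangent}
Let $K\subset M$ and $L\subset N$ be compact subsets of sub-Riemannian manifolds, with $|L|>0$. Suppose that $\F(L)$ is isomorphic to a complemented subspace of $\F(K)$. Then $r_N\leq r_M$. If $r_N=r_M$, then for almost every $y\in L$ there is $x\in K$ such that $G_y$ is a quotient of $G_x$.
\end{theorem}

\begin{corollary}\label{cr:carnot}
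Two Carnot groups of step at most two and dimension at least two have isomorphic free spaces if and only if they are isomorphic.
\end{corollary}

In step two, this strengthens Pansu's theorem \cite{Pansu} that bi-Lipschitz equivalent Carnot groups are isomorphic. Its point is that the free space detects the whole bracket structure, and so distinguishes groups with the same number of generators and the same dimension.

\subsection{Plan of the paper}

Section \ref{sec:prelim} collects the analytic tools. The main one is a sub-Riemannian form of a theorem of De Philippis and Rindler on absolute continuity. In Section \ref{sec:kernels} we represent operators by kernels and prove two restrictions on their atoms. Section \ref{sec:products} computes the diagonal atom of a product of operators, and deduces Theorem \ref{th:tangent} and Corollary \ref{cr:carnot}. Theorems \ref{th:square} and \ref{th:main} are proved in Section \ref{sec:recover}. Finally, Section \ref{sec:generic} contains the proof of Theorem \ref{th:generic}, which is independent of the rest, and some open problems.

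\section{Functions and measures on sub-Riemannian manifolds}\label{sec:prelim}

\subsection{Lipschitz functions and adjoint operators}

Let $M$ be a sub-Riemannian manifold of dimension $n$ and rank $r$, and put $Q=r+2(n-r)$. The letter $C$ stands for constants that may change from line to line. We use the following standard facts.

The distance $d$ induces the topology of $M$, and balls of radius $\rho\leq\operatorname{diam}M$ have volume comparable to $\rho^Q$ \cite{NSW}. In particular $M$ is doubling. By the extension theorem of Lee and Naor \cite{LN}, for each non-empty compact $K\subset M$ there is a bounded projection $E_K$ of $\F(M)$ onto $\F(K)$; see \cite[Proposition 1.8]{CCD}. Here $\F(K)$ is identified with the closed span of $\{\delta(x)-\delta(x'):x,x'\in K\}$.

A Lipschitz function $f$ has a distributional horizontal differential $d_Hf\in L_\infty(M;H^*)$, and $\norm{f}_L=\norm{d_Hf}_\infty$. This differential vanishes almost everywhere on each level set of $f$. Mollifying in charts gives linear maps $f\mapsto f_j$ from $\Lip_0(M)$ to $C^\infty(M)$ such that
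\begin{equation}\label{eq:smoothing}
f_j\to f\text{ uniformly}\qquad\text{and}\qquad\norm{f_j}_L\leq C\norm{f}_L;
\end{equation}
see \cite{GN}. We call a sequence in $\Lip(M)$ \emph{null} if it has bounded Lipschitz constants and tends to $0$ uniformly. The map $d_H$ sends null sequences to weak$^*$ null sequences.

We regard elements of $\F(M)$ as functionals on $\Lip(M)$ that vanish on constants. Since $\F(M)$ is separable, the Krein--\v Smulian theorem shows that such a functional belongs to $\F(M)$ if and only if it tends to $0$ along every null sequence. Likewise, a linear map $T:\Lip(N)\to\Lip_0(M)$ that vanishes on constants is the adjoint of an operator $\F(M)\to\F(N)$ if and only if it sends null sequences to null sequences. We then call $T$ an \emph{adjoint operator}. Real operators are extended to complex functions by linearity.

Let $X,Y$ be smooth horizontal vector fields. For smooth $u$ and Lipschitz $f$, integration by parts gives
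\[
\int_M(Xu\,Yf-Yu\,Xf)=\int_Mf\cdot\big([X,Y]+(\dv X)Y-(\dv Y)X\big)u .
\]
Every smooth section $\omega$ of $\Lambda^2H$ is a finite sum of sections $X\wedge Y$. Hence there is a smooth vector field $Z_\omega$ such that
\begin{equation}\label{eq:divcurl}
\int_M\duality{d_Hu\wedge d_Hf,\omega}=\int_Mf\,Z_\omega u .
\end{equation}
If $\omega$ is a section of $R$, then $Z_\omega$ is horizontal. In that case \eqref{eq:smoothing} shows that \eqref{eq:divcurl} holds for all Lipschitz $u$ as well. This is a form of the div-curl lemma of Murat and Tartar \cite{Murat}.

We also record that a smooth one-form $\eta$ annihilating $H$ satisfies $d\eta(X,Y)=-\eta([X,Y])$. Therefore
\begin{equation}\label{eq:annihilator}
R_x=\{\omega\in\Lambda^2H_x:\duality{d\eta(x),\omega}=0\text{ for all such }\eta\},
\end{equation}
and it suffices to let $\eta$ run through a local frame of the annihilator of $H$.

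\subsection{Admissible measures}

A \emph{horizontal measure} on $M$ is an element $\tau$ of the dual of the space of continuous sections of $H^*$. Equivalently, $\tau=w\mu$ for a finite positive measure $\mu$ and a $\mu$-integrable horizontal vector field $w$. We call $\tau$ \emph{admissible} if the functional $f\mapsto\int d_Hf\,d\tau$ on $C^\infty(M)$ extends to an element $\partial\tau$ of $\F(M)$. By \eqref{eq:smoothing}, the extension is unique and $\norm{\partial\tau}\leq C\norm{\tau}$.

Part (b) of the next lemma follows the argument of \cite[Lemma 11]{Aliaga} for De Leeuw representations. Part (c) is proved for Euclidean domains in \cite{CKK}.

\begin{lemma}\label{lm:admissible}\
\begin{enumerate}[label={\upshape(\alph*)}]
\item The admissible measures form a norm-closed linear space.
\item If $\tau$ is admissible and $h$ is a bounded Borel function, then $h\tau$ is admissible.
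\item For every $m\in\F(M)$ there is $w\in L_1(M;H)$ such that $\duality{f,m}=\int_Md_Hf(w)$ for all $f\in\Lip(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\norm{\partial\tau}\leq C\norm\tau$. If $h$ and $f$ are smooth, then
\[
\int d_Hf\,d(h\tau)=\duality{hf,\partial\tau}-\int f\,d_Hh\,d\tau .
\]
The right-hand side is defined for all Lipschitz $f$, vanishes on constants, and tends to $0$ along null sequences. This proves (b) for smooth $h$. The general case follows from (a), because smooth functions are dense in $L_1(|\tau|)$. Finally, $d_H:\Lip_0(M)\to L_\infty(M;H^*)$ is a weak$^*$ continuous isometry, so its preadjoint is onto. This is (c).
\end{proof}

\subsection{A criterion for absolute continuity}

The next result is due to De Philippis and Rindler \cite{DR} in Euclidean space, and was extended to Carnot groups in \cite{DMMPR}. We need variable coefficients, so we give a proof. As in those papers, it combines a weak type estimate with positivity.

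\begin{proposition}\label{pr:ac}
Let $\nu$ be a finite positive Borel measure on $M$. If $X\nu$ is admissible for every smooth horizontal vector field $X$, then $\nu$ is absolutely continuous.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:admissible}(b) we may assume that $\nu$ is singular, and we must show that $\nu=0$. Choose smooth horizontal fields $X_1,\dots,X_q$ that span $H$ at every point. Let $\Delta=\sum X_i^*X_i$, and let $p_t(x,y)$ be the symmetric kernel of $e^{-t\Delta}$. Write $X^I$ for a product of $|I|$ of the fields. We use the heat kernel bounds of Jerison and S\'anchez-Calle \cite{JS}: for $0<t\leq1$ and $|I|\leq3$,
\begin{equation}\label{eq:heat}
|X^I_yp_t(x,y)|\leq Ct^{-(Q+|I|)/2}e^{-d(x,y)^2/Ct},\qquad
p_t(x,y)\geq C^{-1}t^{-Q/2}\ \text{ if }d(x,y)\leq2\sqrt t .
\end{equation}
We also use the estimate of Rothschild and Stein \cite{RS}: for smooth $g$ and $|I|\leq2$,
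\begin{equation}\label{eq:RS}
\|X^Ig\|_2\leq C(\norm{\Delta g}_2+\norm g_2).
\end{equation}

We have $\Delta f=-\sum X_i(X_if)-Zf$ for a smooth horizontal field $Z$. Apply Lemma \ref{lm:admissible}(c) to $\partial(X_i\nu)$ and $\partial(Z\nu)$. We obtain $V_I\in L_1(M)$ such that
\[
\int\Delta f\,d\nu=\sum_{1\leq|I|\leq2}\int V_I\,X^If,\qquad f\in C^\infty(M).
\]
Put $u_t(x)=\int p_t(x,y)\,d\nu(y)$. By the heat equation, for $0<s<t\leq1$,
\begin{equation}\label{eq:ut}
u_s-u_t=\sum_IT^I_{s,t}V_I,
\end{equation}
where $T^I_{s,t}$ is the integral operator with kernel $k^I_{s,t}(x,y)=\int_s^tX^I_yp_\tau(x,y)\,d\tau$. From \eqref{eq:heat} we get, uniformly in $s$ and $t$,
\[
|k^I_{s,t}(x,y)|\leq Cd(x,y)^{-Q}e^{-d(x,y)^2/Ct},\qquad |(X_i)_yk^I_{s,t}(x,y)|\leq Cd(x,y)^{-Q-1}.
\]
The adjoint of $T^I_{s,t}$ is $X^I\int_s^te^{-\tau\Delta}d\tau$, and $\Delta\int_s^te^{-\tau\Delta}d\tau=e^{-s\Delta}-e^{-t\Delta}$. So \eqref{eq:RS} shows that the operators $T^I_{s,t}$ are uniformly bounded on $L_2$. By the Calder\'on--Zygmund theorem on spaces of homogeneous type \cite[Chapitre III]{CW}, they are uniformly of weak type $(1,1)$.

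Let $V=\sum|V_I|$ and, with a sufficiently large constant $C_1$, define
\[
W_t(x)=t^{-Q/2}\int_Me^{-d(x,y)^2/C_1t}\,V(y)\,dy .
\]
Fix $x$ and a small $t$. Let $B$ be the ball with centre $x$ and radius $\sqrt t$, and split each $V_I$ into its parts inside and outside the doubled ball $2B$. By the kernel bound, the outer parts contribute at most $CW_t(x)$ to \eqref{eq:ut} at every point of $B$. By the weak type bound, the inner parts contribute at most $C|B|^{-1}\int_{2B}V\leq CW_t(x)$, except on a set of volume at most $|B|/2$.

On the other hand, $u_s\to0$ in measure as $s\to0$. Indeed, up to a measure of arbitrarily small mass, $\nu$ is supported on a compact set of volume zero, and \eqref{eq:heat} applies. It follows that $\inf_Bu_t\leq CW_t(x)$. The lower bound in \eqref{eq:heat} now gives
\[
t^{-Q/2}\nu\big(B(x,\sqrt t)\big)\leq CW_t(x).
\]
Let $E$ be a compact set of volume zero, and let $E_t$ be its $\sqrt t$-neighbourhood. Integrating over $x\in E_t$ and using Fubini's theorem, we find $\nu(E)\leq C\int_{E_t}W_t$. The maps $V\mapsto W_t$ are uniformly bounded on $L_1$ and on $L_\infty$, so the family $(W_t)$ is uniformly integrable. Since $|E_t|\to0$, we get $\nu(E)=0$. As $\nu$ is singular, $\nu=0$.
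\end{proof}

\section{Kernels of operators and their atoms}\label{sec:kernels}

\subsection{Kernels}

The representation below is modelled on Kalton's representation of operators on $L_1$ by random measures \cite{Kalton}, in which the atoms also play the leading role.

Let $M$ and $N$ be sub-Riemannian manifolds. A \emph{kernel} from $M$ to $N$ is a family of measures $B(x,dy)$ on $N$, indexed by $x\in M$, with values in $\Hom(H_x,H_y)$. Precisely, in fixed Borel orthonormal frames of the two distributions, $B(x,\cdot)$ is a matrix of signed measures, its total variation is bounded uniformly in $x$, and $x\mapsto B(x,E)$ is Borel for each Borel set $E$. The \emph{atom} $B(x,\{y\}):H_x\to H_y$ is then a bounded Borel function of $(x,y)$. For smooth $g$ on $N$ we write
\[
B[g](x)=\int_Nd_Hg(y)\,B(x,dy)\in H_x^* .
\]

\begin{lemma}\label{lm:kernel}
Let $\mu$ be a finite positive measure on $M$, and let $D:C^\infty(N)\to L_\infty(\mu;H^*)$ be linear with $\norm{Dg}_\infty\leq c\norm g_L$. Then there is a kernel $B$, of total variation at most $Cc$, such that $Dg=B[g]$ $\mu$-almost everywhere for each $g$.
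\end{lemma}

\begin{proof}
Each component of $D$ is an operator into $L_\infty(\mu)$, defined on the subspace $\{d_Hg\}$ of the space of continuous sections of $H^*$ over $N$. It extends to the whole space, because $L_\infty(\mu)$ is injective. Choose Borel representatives of its values on a countable dense $\mathbb{Q}$-linear subspace. Outside a $\mu$-null set they define bounded functionals, that is, horizontal measures on $N$. On the null set put $B=0$.
\end{proof}

A kernel $B$ \emph{represents} an adjoint operator $T:\Lip(N)\to\Lip_0(M)$ if $d_HTg=B[g]$ almost everywhere for each smooth $g$. By Lemma \ref{lm:kernel}, such a kernel always exists. It is far from unique, but its atoms are unique and do not see terms of lower order.

\begin{lemma}\label{lm:atoms}
Let $B,B'$ be kernels, let $E\subset M$ be Borel, and let $U$ be an adjoint operator on $\Lip(N)$. Suppose that $|B[g]-B'[g]|\leq C\norm{Ug}_\infty$ almost everywhere on $E$, for each smooth $g$. Then for almost every $x\in E$ we have $B(x,\{y\})=B'(x,\{y\})$ for all $y\in N$.
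\end{lemma}

\begin{proof}
By separability in the $C^1$ norm, for almost every $x\in E$ the inequality holds for all smooth $g$ at once. Fix such an $x$, a point $y\in N$ and $\xi\in T_y^*N$. In a chart, put $g_j(z)=\chi(j(z-y))\,\xi(z-y)$, where $\chi$ is a smooth bump function equal to $1$ near the origin. Then $(g_j)$ is null, and $dg_j$ converges boundedly to $\xi$ at $y$ and to $0$ elsewhere. Hence $\norm{Ug_j}_\infty\to0$, while $B[g_j](x)-B'[g_j](x)$ tends to $\xi\circ(B(x,\{y\})-B'(x,\{y\}))$.
\end{proof}

\subsection{Atoms along a smooth map}

The first restriction on atoms comes from testing against rapidly oscillating functions, as in Tartar's localisation principle for H-measures \cite{Tartar}. We need a familiar fact from linear algebra.

\begin{lemma}\label{lm:linear}
Let $\alpha,\beta:V\to W$ be linear maps between finite-dimensional spaces. If $\rank\alpha\geq2$ and $\alpha v\wedge\beta v=0$ for all $v$, then $\beta$ is a scalar multiple of $\alpha$.
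\end{lemma}

\begin{proof}
Outside $\ker\alpha$ we have $\beta v=c(v)\alpha v$. Considering $v+v'$ shows that $c(v)=c(v')$ whenever $\alpha v$ and $\alpha v'$ are independent. As $\rank\alpha\geq2$, the function $c$ is constant, and its domain is dense in $V$.
\end{proof}

\begin{proposition}\label{pr:along}
Let $B$ represent an adjoint operator $T:\Lip(N)\to\Lip_0(M)$, and let $\psi:M\to N$ be smooth. Then for almost every $x\in M$,
\[
\big(\xi\circ D\psi(x)|_{H_x}\big)\wedge\big(\xi\circ B(x,\{\psi(x)\})\big)=0\qquad\text{for all }\xi\in T^*_{\psi(x)}N .
\]
\end{proposition}

\begin{proof}
Fix real $\varphi,h\in C^\infty(N)$ and a smooth section $\omega$ of $\Lambda^2H$ over $M$. For $\lambda\geq1$ put
\[
g_\lambda=\lambda^{-1}he^{i\lambda\varphi},\qquad u_\lambda=\lambda^{-1}e^{-i\lambda\varphi\circ\psi}.
\]
The functions $Z_\omega u_\lambda$ are uniformly bounded, and $Tg_\lambda\to0$ uniformly as $\lambda\to\infty$. So \eqref{eq:divcurl} gives $\int\duality{d_Hu_\lambda\wedge d_HTg_\lambda,\omega}\to0$. Up to an error $O(1/\lambda)$, this integral equals
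\[
\int_M\int_Ne^{i\lambda(\varphi(y)-\varphi(\psi(x)))}h(y)\duality{m_x(dy),\omega(x)}\,dx,
\]
where $m_x(dy)=d_H(\varphi\circ\psi)(x)\wedge\big(d_H\varphi(y)B(x,dy)\big)$.

Average over $\lambda\in[\Lambda,2\Lambda]$ and let $\Lambda\to\infty$. The averaged exponential converges boundedly to the indicator of $\{\varphi(y)=\varphi(\psi(x))\}$. Now $\omega$ is arbitrary, and $h$ may run through a countable dense subset of $C(N)$. Hence, for almost every $x$, the restriction of $m_x$ to that level set is zero. In particular $m_x(\{\psi(x)\})=0$, which is the assertion for $\xi=d\varphi(\psi(x))$. To finish, let $\varphi$ run through the rational combinations of the coordinates of an embedding of $N$ into Euclidean space. Their differentials are dense in every cotangent space.
\end{proof}

Take $M=N$ and $\psi=\id$. Since $r_M\geq2$, Lemma \ref{lm:linear} shows that the diagonal atom is a scalar. Together with Lemma \ref{lm:atoms}, this justifies the following definition.

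\begin{definition}
The \emph{symbol} of an adjoint operator $T:\Lip(M)\to\Lip_0(M)$ is the function $\sigma(T)\in L_\infty(M)$ given by
\[
B(x,\{x\})=\sigma(T)(x)\,\id_{H_x}\quad\text{almost everywhere},
\]
where $B$ is any kernel representing $T$. For $P\in\mathcal{B}(\F(M))$ we put $\sigma(P)=\sigma(P^*)$.
\end{definition}

The map $\sigma$ is linear and bounded. By Lemma \ref{lm:atoms}, the weighting operator $g\mapsto h\cdot(g-g(0))$ has symbol $h$ for every smooth $h$. Moreover, $E_K^*g-g$ is constant on $K$, so $d_HE_K^*g=d_Hg$ almost everywhere on $K$. The same lemma then gives
\begin{equation}\label{eq:EK}
\sigma(E_K)=1\quad\text{almost everywhere on }K.
\end{equation}

\subsection{Atoms and brackets}

The second restriction says that every atom extends to a homomorphism of tangent groups. We compare the two manifolds through \eqref{eq:divcurl}. On $M$, a Jacobian along a relation tends weakly to zero when its arguments do. On $N$, we construct small functions whose Jacobians along non-relations stay large. They are wave packets in the style of C\'ordoba and Fefferman \cite{CF}.

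\begin{proposition}\label{pr:brackets}
Let $B$ represent an adjoint operator $T:\Lip(N)\to\Lip_0(M)$. Then for almost every $x\in M$,
\[
\Lambda^2B(x,\{y\})(R_x)\subset R_y\qquad\text{for all }y\in N .
\]
\end{proposition}

\begin{proof}
Identify a chart of $N$ with an open set $O\subset\RR^n$. Fix a smooth one-form $\eta$ on $O$ that annihilates $H$, and real functions $\chi\in C_c^\infty(O)$ and $b\in C_c^\infty(\RR^n)$ with $\int b^2=1$. For small $\ep>0$ and $s\in O$, define a smooth function on $N$ by
\[
g_s(y)=\ep^{1-n/2}\,\chi(s)\,b\Big(\frac{y-s}{\ep}\Big)\,e^{i\eta(s)(y-s)/\ep^2}.
\]
Write $u=(y-s)/\ep$ and let $v\in H_y$ be a unit vector. Since $\eta(y)v=0$, we have $\eta(s)v=-\ep\,(\partial_u\eta)(y)v+O(\ep^2)$ for $u$ in the support of $b$. Therefore
\[
dg_s(y)v=\ep^{-n/2}\chi(s)\,e^{i\eta(s)(y-s)/\ep^2}\big(\partial_vb(u)-i\,b(u)\,(\partial_u\eta)(y)v+O(\ep)\big),
\]
and this vanishes for $u$ outside the support of $b$. It follows that, uniformly in $y$,
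\begin{equation}\label{eq:packets}
\int|g_s(y)|^2\,ds\leq C\ep^2,\qquad\int|d_Hg_s(y)|^2\,ds\leq C .
\end{equation}

Consider the bilinear forms on $H_y\times H_{y'}$ given by
\[
K_\ep(y,y')(v,v')=\im\int\overline{dg_s(y)v}\;dg_s(y')v'\,ds .
\]
They are uniformly bounded. For fixed $y\neq y'$ they vanish once $\ep$ is small. For $y=y'$, we use the identity
\[
-\int b(u)\,\partial_vb(u)\,(\partial_u\eta)(y)v'\,du=\tfrac12(\partial_v\eta)(y)v',
\]
which is an integration by parts, and the same identity with $v$ and $v'$ exchanged. They give
\begin{equation}\label{eq:diag}
\lim_{\ep\to0}K_\ep(y,y)(v,v')=\tfrac12\chi(y)^2\big((\partial_v\eta)(y)v'-(\partial_{v'}\eta)(y)v\big)=\tfrac12\chi(y)^2\,d\eta(y)(v,v').
\end{equation}

Put $f_s=Tg_s$. The map $s\mapsto g_s$ is continuous into $C^1(N)$, so we may integrate in $s$ and use $d_Hf_s=B[g_s]$. By Minkowski's inequality and \eqref{eq:packets}, $\int|d_Hf_s(x)|^2ds\leq C$ almost everywhere. Also
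\[
\Big(\int|f_s(x)|^2ds\Big)^{1/2}=\sup_{\norm\rho_2\leq1}\Big|T\Big(\int\rho(s)g_s\,ds\Big)(x)\Big| .
\]
By \eqref{eq:packets}, the functions $\int\rho(s)g_s\,ds$ have uniformly bounded Lipschitz constants and are $O(\ep)$ uniformly. Since $T$ preserves null sequences, the supremum tends to $0$ as $\ep\to0$, uniformly in $x$.

Let $\omega$ be a smooth section of $R$ over $M$. Then $Z_\omega$ is horizontal, so \eqref{eq:divcurl} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{eq:jac}
\int_M\int\duality{d_H\bar f_s\wedge d_Hf_s,\omega}\,ds\,dx=\int_M\int f_s\,Z_\omega\bar f_s\,ds\,dx\longrightarrow0 .
\end{equation}
We now compute the limit of the left-hand side. For $X,Y\in H_x$ we have
\[
\int\duality{d_H\bar f_s(x)\wedge d_Hf_s(x),X\wedge Y}ds=2i\iint K_\ep(y,y')\big(B(x,dy)X,B(x,dy')Y\big).
\]
A product of two measures charges the diagonal only at their common atoms. So, by dominated convergence and \eqref{eq:diag}, this tends to
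\[
i\sum_y\chi(y)^2\duality{d\eta(y),\Lambda^2B(x,\{y\})(X\wedge Y)}.
\]
Inserting this in \eqref{eq:jac}, we obtain
\[
\int_M\sum_y\chi(y)^2\duality{d\eta(y),\Lambda^2B(x,\{y\})\,\omega(x)}dx=0 .
\]
We may multiply $\omega$ by any smooth function, so the sum vanishes for almost every $x$. Letting $\chi$ run through a suitable countable family, we see that for almost every $x$ each term $\duality{d\eta(y),\Lambda^2B(x,\{y\})\omega(x)}$, $y\in O$, vanishes. Finitely many choices of $O$, $\eta$ and $\omega$ suffice to cover $N$, span the annihilator of $H$, and span $R$. Now \eqref{eq:annihilator} completes the proof.
\end{proof}

\section{Products of operators and tangent groups}\label{sec:products}

\subsection{The symbol of a product}

We now come to the central step. There are two difficulties in composing kernels. An adjoint operator does not preserve smoothness. Moreover, the kernel of one factor may live on a set of volume zero, where Proposition \ref{pr:brackets} says nothing about the other factor. The first is overcome by choosing the kernel relative to a larger measure, and the second by Proposition \ref{pr:ac}.

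\begin{theorem}\label{th:product}
Let $S:\Lip(M)\to\Lip_0(N)$ and $T:\Lip(N)\to\Lip_0(M)$ be adjoint operators, and let $A$ represent $S$. Then there are a kernel $B$ representing $T$ and signed measures $c_y$ on $M$, $y\in N$, with the following properties.
\begin{enumerate}[label={\upshape(\alph*)}]
\item For almost every $y$, we have $B(x,\{y\})\,A(y,dx)=c_y(dx)\,\id_{H_y}$ as measures on $M$.
\item For smooth $h$, the operator $U_hg=S(h\,Tg)$ has symbol $\sigma(U_h)(y)=\int h\,dc_y$. In particular, $\sigma(ST)(y)=c_y(M)$ almost everywhere.
\item If $r_M<r_N$, then $c_y=0$ for almost every $y$.
\item If $r_M=r_N$, then the measure $\int_N|c_y|\,dy$ on $M$ is absolutely continuous. Moreover, for almost every $y$ and $|c_y|$-almost every $x$, the atom $B(x,\{y\})$ is invertible and $\Lambda^2B(x,\{y\})(R_x)\subset R_y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Define a finite measure on $N\times M$ by $\pi(dy,dx)=|A(y,\cdot)|(dx)\,dy$, and write
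\[
A(y,dx)\,dy=a(y,x)\,\pi(dy,dx),\qquad a(y,x)\in\Hom(H_y,H_x).
\]
Let $\mu$ be the sum of the volume on $M$ and the marginal of $\pi$ on $M$. For a bounded Borel field $Y(y,x)\in H_y$, let $\tau_Y$ be the horizontal measure on $M$ defined by
\[
\int\theta\,d\tau_Y=\int\theta(x)\big(a(y,x)Y(y,x)\big)\,d\pi(y,x)
\]
for continuous sections $\theta$ of $H^*$. Clearly $\tau_Y\ll\mu$.

We claim that every $\tau_Y$ is admissible. If $Y$ depends only on $y$, then
\begin{equation}\label{eq:tauY}
\int d_Hf\,d\tau_Y=\int_Nd_HSf(Y),\qquad f\in C^\infty(M),
\end{equation}
and the right-hand side defines an element of $\F(M)$. By Lemma \ref{lm:admissible}(b), the claim also holds for fields $h(x)Y(y)$ with $h$ bounded and Borel. Sums of these are dense in the norm of $L_1(\pi)$, so Lemma \ref{lm:admissible}(a) proves the claim.

Next we extend $d_H$ to the measure $\mu$. Fix a free ultrafilter on $\mathbb{N}$. For $f\in\Lip_0(M)$, let $\nabla f\in L_\infty(\mu;H^*)$ be the weak$^*$ limit along it of $d_Hf_j$, with $f_j$ as in \eqref{eq:smoothing}. The map $\nabla$ is linear and bounded, and $\nabla f=d_Hf$ almost everywhere for the volume. Let $h$ be smooth. Apply \eqref{eq:tauY} to $hf_j$ and pass to the limit. As $Y$ is arbitrary, we get
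\begin{equation}\label{eq:chain}
d_HS(hf)(y)=\int_M\big(h\nabla f+f\,d_Hh\big)(x)\,A(y,dx)\quad\text{for almost every }y.
\end{equation}

By Lemma \ref{lm:kernel}, there is a kernel $B$ with $\nabla Tg=B[g]$ $\mu$-almost everywhere for smooth $g$. In particular $B$ represents $T$. Put
\[
B_h(y,dy')=\int_Mh(x)\,B(x,dy')\,A(y,dx).
\]
This is a kernel from $N$ to $N$. Taking $f=Tg$ in \eqref{eq:chain}, we find
\[
|d_HU_hg-B_h[g]|\leq C\norm{Tg}_\infty\quad\text{almost everywhere},
\]
with $C$ depending on $h$. The operator $U_h$ preserves null sequences, so it is an adjoint operator. By Lemma \ref{lm:atoms}, its atoms are those of $B_h$. Thus
\[
\int_Mh(x)\,B(x,\{y\})\,A(y,dx)=\sigma(U_h)(y)\,\id_{H_y}\quad\text{for almost every }y .
\]
Let $h$ run through a countable dense subset of $C(M)$. It follows that, for almost every $y$, the measure $B(x,\{y\})A(y,dx)$ takes only scalar values. This defines $c_y$ and proves (a) and (b).

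By (a), there is a Borel function $c$ such that $c_y(dx)\,dy=c(y,x)\,\pi(dy,dx)$ and
\[
B(x,\{y\})\,a(y,x)=c(y,x)\,\id_{H_y}\qquad\pi\text{-almost everywhere}.
\]
Let $W$ be the set where this identity holds and $c\neq0$. On $W$, the map $a(y,x)$ is injective. This proves (c).

Now suppose that $r_M=r_N$. Then $a(y,x)$ and $B(x,\{y\})$ are invertible on $W$. Let $W_m$ be the part of $W$ where $\|a^{-1}\|\leq m$, and let $\nu_m$ be the marginal on $M$ of the restriction of $\pi$ to $W_m$. Given a smooth horizontal field $X$ on $M$, put $Y(y,x)=a(y,x)^{-1}X(x)$ on $W_m$ and $Y=0$ elsewhere. Then $\tau_Y=X\nu_m$, so $X\nu_m$ is admissible. By Proposition \ref{pr:ac}, $\nu_m$ is absolutely continuous for every $m$. Hence so is $\int|c_y|\,dy$. In particular, this measure gives no mass to the exceptional set in Proposition \ref{pr:brackets}, and (d) follows.
\end{proof}

\subsection{Tangent groups as isomorphic invariants}

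\begin{proof}[Proof of Theorem \ref{th:tangent}]
Choose operators $J:\F(L)\to\F(K)$ and $P:\F(K)\to\F(L)$ with $PJ=\id$. Apply Theorem \ref{th:product} to $S=(JE_L)^*$ and $T=(PE_K)^*$. Since $ST=E_L^*$, part (b) and \eqref{eq:EK} give $c_y(M)=1$ for almost every $y\in L$. So $r_N\leq r_M$ by (c). If $h$ vanishes on $K$, then $U_h=0$. Thus (b) also shows that $c_y$ is supported on $K$ for almost every $y$. If $r_N=r_M$, the conclusion now follows from (d).
\end{proof}

For separated manifolds, complementation between free spaces over subsets reduces to inclusion.

\begin{corollary}
Let $M$ be separated, and let $K,L\subset M$ be closures of non-empty open sets. Then $\F(L)$ is isomorphic to a complemented subspace of $\F(K)$ if and only if $L\subset K$.
\end{corollary}

\begin{proof}
If $L\subset K$, restrict $E_L$ to $\F(K)$. Conversely, all tangent groups of $M$ have the same dimension, so $G_y$ is a quotient of $G_x$ only if $x=y$. Theorem \ref{th:tangent} gives $|L\setminus K|=0$, and hence $L\subset K$.
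\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:carnot}]
Isomorphic Carnot groups are bi-Lipschitz equivalent, so only one implication needs proof. We first place a ball of a given group $G$ inside a closed manifold. Write $G=\RR^r\times\RR^k$, with bracket given by a surjection $\Omega:\Lambda^2\RR^r\to\RR^k$. Its horizontal frame is
\[
X_i=\partial_{x_i}-\tfrac12\sum_jx_j\,\Omega(e_i\wedge e_j)\cdot\partial_z .
\]
Choose a rational surjection $\widetilde\Omega$ close to $\Omega$. The corresponding group $\widetilde G$, with frame $\widetilde X_i$, has a cocompact lattice $\Gamma$. After dilating $\Gamma$, we may assume that the Euclidean unit ball injects into $M=\Gamma\backslash\widetilde G$. On that ball replace $\widetilde X_i$ by $\widetilde X_i+\chi\cdot(X_i-\widetilde X_i)$, where $\chi$ is a fixed bump function equal to $1$ near the origin. This perturbation is small in the $C^1$ norm, so the step is still at most two.

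A small closed ball $K\subset M$ around the origin is isometric to a ball of $G$, and $G_x\cong G$ for all $x\in K$. The free space over a Carnot group is isomorphic to the free space over each of its balls \cite{AACD}, so $\F(K)\cong\F(G)$.

If $\F(G)\cong\F(G')$, we can therefore apply Theorem \ref{th:tangent} in both directions. It shows that $G$ and $G'$ have the same rank and that each is a quotient of the other. So they are isomorphic.
\end{proof}

\section{Recovering the manifold from its free space}\label{sec:recover}

\subsection{A multiplicative symbol}

\begin{proof}[Proof of Theorem \ref{th:square}]
We know that $\sigma$ is linear, bounded and unital, and that its range contains $C^\infty(M)$. Let $S$ and $T$ be adjoint operators on $\Lip(M)$, and apply Theorem \ref{th:product} with $N=M$. By (d), for almost every $y$ the measure $c_y$ is concentrated on points $x$ with $G_x\cong G_y$. As $M$ is separated, it is concentrated at $y$. So (a) and (b) give
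\[
\sigma(ST)(y)\,\id=c_y(\{y\})\,\id=B(y,\{y\})A(y,\{y\})=\sigma(T)(y)\,\sigma(S)(y)\,\id .
\]
Hence $\sigma$ is multiplicative.

Suppose that $J:\F(M)^m\to\F(M)^l$ has a bounded left inverse $P$. Apply $\sigma$ to the entries of the operator matrices $J$ and $P$. At almost every point, this factors the $m\times m$ identity matrix through $\RR^l$. Thus $m\leq l$.
\end{proof}

We shall need a local version of the last argument.

\begin{corollary}\label{cr:twice}
Let $M$ be separated and let $K\subset M$ be compact with $|K|>0$. Then $\F(K)\oplus\F(K)$ is not isomorphic to a complemented subspace of $\F(M)$.
\end{corollary}

\begin{proof}
Otherwise there are $J_i:\F(K)\to\F(M)$ and $P_i:\F(M)\to\F(K)\subset\F(M)$, $i=1,2$, with $P_iJ_j=\delta_{ij}\,\id$. By \eqref{eq:EK}, $\sigma(P_i)\,\sigma(J_jE_K)=\delta_{ij}$ almost everywhere on $K$. This is impossible, as the matrix on the left has rank at most one.
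\end{proof}

\subsection{The Banach--Stone theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
The implication (iv)$\Rightarrow$(iii) follows from compactness, and (iii)$\Rightarrow$(i) is clear. If (i) holds, then Theorem \ref{th:tangent}, applied in both directions, shows that the ranks agree and then that the dimensions agree. So (i)$\Rightarrow$(ii).

Assume (ii). There are adjoint operators $S$ and $T$ as in Theorem \ref{th:product} such that $ST$ is the identity on $\Lip_0(N)$. Let $A$, $B$ and $c_y$ be as in that theorem, so that $c_y(M)=1$ almost everywhere. We construct $\phi$ and establish its properties in four steps.

\medskip
\emph{Step 1: construction of a smooth map $\phi:N\to M$.}
The spaces $R_x$ and $R_y$ have the same dimension, so the inclusion in Theorem \ref{th:product}(d) is an equality. Since $M$ is separated, for almost every $y$ there is a single point $\phi(y)$ such that $c_y=\delta_{\phi(y)}$. By part (a) of that theorem,
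\[
B(\phi(y),\{y\})\,A(y,\{\phi(y)\})=\id_{H_y}.
\]
Both factors are bounded uniformly in $y$. Hence, for some $C$ and almost every $y$, the triple $(y,\phi(y),A(y,\{\phi(y)\}))$ belongs to the set
\[
\Sigma=\{(y,x,\beta):\beta:H_y\to H_x\text{ invertible},\ \|\beta\|,\|\beta^{-1}\|\leq C,\ \Lambda^2\beta(R_y)=R_x\}.
\]
This set is compact, so its projection to $N$ is all of $N$. Because $\Theta_M$ is injective, each $y\in N$ determines $x$ uniquely, and determines $\beta$ up to a scalar. This defines $\phi(y)$ and a class $[\beta(y)]$ for every $y\in N$.

Let $e(y):\RR^r\to H_y$ be a smooth local frame on $N$. Then
\[
\Theta_M\big(\phi(y),[\beta(y)e(y)]\big)=\Theta_N(y,[e(y)]).
\]
The map $y\mapsto(\phi(y),[\beta(y)e(y)])$ takes its values locally in a compact subset of $\mathcal{P}(M)$, on which $\Theta_M$ is a homeomorphism. So it is continuous. A continuous lift of a smooth map through an immersion is smooth. Thus $\phi$ is smooth, and we can choose $\beta(y)$ to depend smoothly on $y$ near any given point.

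\medskip
\emph{Step 2: $\phi$ maps horizontal vectors to horizontal vectors.}
Apply Proposition \ref{pr:along} to $S$ and $\phi$. For almost every $y$, the atom $A(y,\{\phi(y)\})$ is a non-zero multiple of $\beta(y)$, so it has rank $r\geq2$. Lemma \ref{lm:linear}, applied to the transposed maps, shows that $D\phi(y)|_{H_y}$ is a multiple of $\beta(y)$. By continuity this holds for every $y$. So locally
\begin{equation}\label{eq:alpha}
D\phi(y)|_{H_y}=\alpha(y)\beta(y)
\end{equation}
for a smooth real function $\alpha$.

\medskip
\emph{Step 3: $\phi$ is a local diffeomorphism.}
We first show that $\alpha$ has no zeros. Let $Y_1,\dots,Y_r$ be a local horizontal frame on $N$, and let $\omega=\sum_{i<j}\omega_{ij}Y_i\wedge Y_j$ be a smooth local section of $R$. In local coordinates on $M$, \eqref{eq:alpha} reads $Y_j\phi=\alpha\,\beta Y_j$. Therefore
\[
[Y_i,Y_j]\phi=(Y_i\alpha)\,\beta Y_j-(Y_j\alpha)\,\beta Y_i+O(|\alpha|).
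\]
The field $\sum\omega_{ij}[Y_i,Y_j]$ is horizontal, so applying it to $\phi$ gives $O(|\alpha|)$. Since $\beta$ is invertible, the contraction of $\omega$ with $d_H\alpha$ is $O(|\alpha|)$.

No non-zero $\zeta\in H_y^*$ has zero contraction with every element of $R_y$. Otherwise $R_y\subset\Lambda^2(\ker\zeta)$, so every automorphism of $H_y$ that fixes $\ker\zeta$ pointwise preserves $R_y$. Some of these automorphisms are not scalar, and transporting one by $\beta(y)$ contradicts the injectivity of $\Theta_M$. Letting $\omega$ run through a local frame of $R$, we conclude that locally
\[
|d_H\alpha|\leq C|\alpha| .
\]
Nearby points are joined by short horizontal curves, so Gronwall's inequality shows that the set $\{y:D\phi(y)|_{H_y}=0\}$ is open. It is also closed. If it were all of $N$, then $\phi$ would be constant and $\int|c_y|\,dy$ would be a non-zero point mass, contrary to Theorem \ref{th:product}(d). So it is empty, and $D\phi(H_y)=H_{\phi(y)}$ for all $y$.

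Suppose that $\xi\in T^*_{\phi(y)}M$ annihilates the range of $D\phi(y)$. Then $\xi$ annihilates $H_{\phi(y)}$, so it extends to a smooth one-form $\eta$ that annihilates $H$. The form $\phi^*\eta$ annihilates $H$ on $N$ and vanishes at $y$. Hence, for horizontal fields $Y,Y'$, we have at $y$
\[
d\eta(D\phi\,Y,D\phi\,Y')=d(\phi^*\eta)(Y,Y')=-\phi^*\eta([Y,Y'])=0 .
\]
So $d\eta$ vanishes on $H_{\phi(y)}$. This means that $\xi$ also annihilates all brackets of horizontal fields, and therefore $\xi=0$. Thus $D\phi(y)$ is onto, and it is invertible because the dimensions agree.

\medskip
\emph{Step 4: $\phi$ is bijective.}
As $N$ is compact and $M$ is connected, $\phi$ is a covering map. Suppose that it has at least two sheets. A small closed ball $K\subset M$ then has two disjoint lifts $K_1,K_2\subset N$. Both are bi-Lipschitz equivalent to $K$, since $\phi$ preserves the distributions. They are at positive distance from each other, so
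\[
\F(K_1\cup K_2)\cong\F(K)\oplus\F(K)\oplus\RR .
\]
This space is complemented in $\F(N)$, and hence isomorphic to a complemented subspace of $\F(M)$. That contradicts Corollary \ref{cr:twice}. So $\phi$ is a diffeomorphism, and (iv) holds.
\end{proof}

\section{Generic distributions}\label{sec:generic}

It remains to show that rigid and separated manifolds are plentiful. That generic distributions have many local invariants is classical; see \cite{Montgomery}. The precise form that we need follows from transversality and a count of dimensions.

Put $m=\binom r2$ and $\mathcal{S}=\Hom(\Lambda^2\RR^r,\RR^k)$, so that $\dim\mathcal{S}=km$. The group $GL_r\times GL_k$ acts on $\mathcal{S}$ by changes of basis. We first estimate the set of elements with extra symmetries.

\begin{lemma}\label{lm:stabiliser}
Let $k\geq24$ and $r\geq26k$. Let $\mathcal{N}$ be the set of $\Omega\in\mathcal{S}$ such that $\Omega\circ\Lambda^2g=h\circ\Omega$ for some non-scalar $g\in GL_r$ and some $h\in GL_k$. Then $\mathcal{N}$ is semialgebraic and has codimension greater than $r+k$.
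\end{lemma}

\begin{proof}
All the sets below are semialgebraic, by the Tarski--Seidenberg theorem. Let $V=\RR^r$. For non-scalar $g\in GL_r$, let $E\subset V$ be a subspace of largest dimension with $E\cap gE=\{0\}$, and put $e=e(g)=\dim E$. Then $1\leq e\leq r/2$.

We claim that the matrices with $e(g)=e$ form a set of dimension at most $4er+1$. By maximality, $v$ and $gv$ are dependent modulo $W=E+gE$ for every $v\in V$. If $\dim V/W\geq2$, Lemma \ref{lm:linear} gives a real $\lambda$ with $(g-\lambda)V\subset W$, so $\rank(g-\lambda)\leq2e$. Such matrices form a set of dimension at most $4er+1$. Otherwise $r\leq2e+1$, and then $r^2\leq4er$. The claim follows.

Next we bound the rank of $\Lambda^2g-\lambda$ from below, for complex $\lambda$. The quotient map $\Lambda^2V\to\Lambda^2(V/E)$ annihilates $E\wedge V$. After complexification, it therefore sends $(\Lambda^2g-\lambda)(E\wedge V)$ onto the image of $gE\wedge V$. Since $gE$ injects into $V/E$, we get
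\[
\rank(\Lambda^2g-\lambda)\geq e(r-2e)+\binom e2\geq\frac{e(r-2)}4 .
\]
Put $h$ in triangular form over $\mathbb{C}$. The linear map $\Omega\mapsto\Omega\circ\Lambda^2g-h\circ\Omega$ then becomes block triangular, with $k$ diagonal blocks of the above kind. So its kernel has codimension at least $ke(r-2)/4$ in $\mathcal{S}$.

Allowing $g$ and $h$ to vary, we conclude that the codimension of $\mathcal{N}$ is at least
\[
\min_{e\geq1}\Big(\frac{ke(r-2)}4-4er-1-k^2\Big)=r\Big(\frac k4-4\Big)-\frac k2-1-k^2 .
\]
This exceeds $r+k$, because $r(k/4-5)\geq rk/24\geq k^2+2k>k^2+\frac32k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
Distributions are sections of a Grassmann bundle over $M$. In suitable local coordinates $(x,z)\in\RR^r\times\RR^k$, a distribution is spanned by fields $X_i=\partial_{x_i}+a_i\cdot\partial_z$, where the functions $a_i$ take values in $\RR^k$. Its bracket at a point $p$ is the element $\Omega(p)\in\mathcal{S}$ given by
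\[
\Omega(p)(e_i\wedge e_j)=Da_j(p)X_i(p)-Da_i(p)X_j(p),
\]
and $R_p=\ker\Omega(p)$. For fixed $a(p)$, the element $\Omega(p)$ is a surjective linear function of $Da(p)$. For a fixed $1$-jet and a fixed $v\neq0$, the derivative $\partial_v\Omega(p)$ is a surjective affine function of $D^2a(p)$, because $D^2a(p)(v,\cdot)$ can be prescribed freely.

Consider the following four events. Each is a semialgebraic condition on jets, and does not depend on the coordinates.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item $\Omega(p)$ is not surjective. This has codimension $m-k+1$ in the space of $1$-jets.
\item $\Omega(p)$ and $\Omega(q)$ lie in the same orbit, where $p\neq q$. This has codimension at least $km-r^2-k^2$ in the space of pairs of $1$-jets.
\item $\Omega(p)\in\mathcal{N}$. Under the hypotheses of (a), this has codimension greater than $n$, by Lemma \ref{lm:stabiliser}.
\item For some $v\neq0$, $\partial_v\Omega(p)$ is tangent to the orbit of $\Omega(p)$. This has codimension at least $km-r^2-k^2-n$ in the space of $2$-jets.
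\end{enumerate}
Under the hypotheses of (a), the codimensions in (1), (3) and (4) exceed $n$, and the codimension in (2) exceeds $2n$. A semialgebraic set is a finite union of submanifolds. We apply the jet and multijet transversality theorems \cite[Theorems II.4.9 and II.4.13]{GG}, which hold equally for sections of a fibre bundle. They give a residual set of distributions for which none of the four events occurs. Under the hypothesis of (b), the same argument excludes (2), and this proves (b).

Now let $H$ be a distribution that avoids all four events. It has step two, by the absence of (1). In the frame $(X_i)$ we have
\[
\Theta_M(p,[g])=\ker\big(\Omega(p)\circ\Lambda^2g\big).
\]
Two surjections onto $\RR^k$ have the same kernel exactly when they differ by an element of $GL_k$. So the absence of (2) and (3) shows that $\Theta_M$ is injective.

By equivariance, it is enough to check the immersion property at points $(p,[\id])$. Suppose that the differential of $\Theta_M$ annihilates a tangent vector $(v,Y)$, where $Y$ is an $r\times r$ matrix taken modulo scalars. Let $\widehat Y$ be the derivative of $\Lambda^2e^{tY}$ at $t=0$. Then $\partial_v\Omega(p)+\Omega(p)\widehat Y$ vanishes on $R_p$, so it equals $h\Omega(p)$ for some $k\times k$ matrix $h$. Thus $\partial_v\Omega(p)$ is tangent to the orbit, and $v=0$ by the absence of (4). It follows that $\widehat Y$ preserves $R_p$, and so does $\Lambda^2e^{tY}$ for every $t$. By the absence of (3), $Y$ is scalar. Hence $\Theta_M$ is an immersion and $M$ is rigid.
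\end{proof}

Neither part of the theorem is vacuous. Part (a) applies to tori, and part (b) applies to the quotients $\Gamma\backslash\widetilde G$ used in the proof of Corollary \ref{cr:carnot}. In particular, there is a closed $12$-dimensional manifold with a geodesic metric whose free space is not isomorphic to its square.

We close with two questions that our method leaves open. The identity \eqref{eq:divcurl} only detects relations between brackets of length two. Also, the manifolds in Theorem \ref{th:square} have non-abelian tangent groups, and this is essential to the argument.

\begin{problem}\
\begin{enumerate}[label={\upshape(\alph*)}]
\item Does Corollary \ref{cr:carnot} hold for Carnot groups of arbitrary step?
\item Is there an infinite subset $M$ of a Euclidean space such that $\F(M)$ is not isomorphic to its square?
\end{enumerate}
\end{problem}

\end{document}
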